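# Square-root iteration bounds for infeasible interior-point methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** Infeasible interior-point methods apply Newton's method to the original optimality conditions, starting from a point that violates the linear equations. Since 1994, their guarantees have been $O(n\ln\frac1\varepsilon)$ iterations for predictor-corrector schemes and $O(n^2\ln\frac1\varepsilon)$ for the classical long-step scheme. From a feasible start, the same schemes need only $O(\sqrt n\ln\frac1\varepsilon)$ and $O(n\ln\frac1\varepsilon)$ iterations. We close both gaps, under the usual assumption on the starting point and without embedding the problem into a larger one. The results cover linear, convex quadratic and semidefinite programs, and monotone linear complementarity problems. We also obtain the square-root bound in a wide neighborhood, and for every cone with a self-concordant barrier. For an arbitrary centered start, the predictor-corrector bound is $O(\sqrt{nL(L+\theta)})$, where $L=\ln\frac1\varepsilon$ and $\theta$ is the size of a solution relative to the start. A family of linear programs shows that this is sharp when $L=O(\theta)$.

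## 1 Introduction

**Motivation.** The best complexity bounds for primal-dual path-following assume a strictly feasible starting point. Such a point is rarely available. Hence many implementations, going back to [9], start from a positive point and let the Newton steps reduce the residuals together with the duality gap. These are the *infeasible* interior-point methods.

Their global convergence was proved in [6]. Polynomial bounds followed for a start $x_0=s_0=\zeta e$ that dominates some solution. With $L=\ln\frac1\varepsilon$, the long-step scheme needs $O(n^2L)$ iterations [26, 10], and predictor-corrector schemes need $O(nL)$ iterations [10, 19]. In both cases the dependence on $n$ is the square of that for a feasible start. To our knowledge, it has remained open whether this loss is necessary. Roos [22] stated a conjecture that would give an $O(\sqrt nL)$ infeasible method, but Gu and Roos [4] disproved it.

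We show that there is no loss. The earlier analyses bound every stepsize from below, whereas we bound the stepsizes only on average.

This idea is taken from Dvurechensky and Nesterov [3]. They follow a path for a self-concordant function that is not a barrier, so the relative steps $\alpha_k$ have no useful uniform lower bound. They bound $\sum_k1/\alpha_k$ by the total decrease of the function, and then compare it with $\sum_k\alpha_k$. In our setting there is no objective that decreases along the path. Its role is taken by Jensen's inequality for the duality gap, which is a convex function on the affine set of possible velocities.

**Related work.** The infeasible bounds were extended to semidefinite programming and symmetric cones in [7, 20, 21]. The bound $O(nL)$ was also obtained with full Newton steps [22], and with arc search in a wide neighborhood [24]. The bound $O(\sqrt nL)$ was known for feasible or nearly feasible starts; see [20].

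A different way to handle an infeasible start is to introduce additional variables. The homogeneous self-dual model [25] and the constructions in [18, 5] give square-root bounds in this way. They follow other paths with other Newton systems. Our subject is the direct methods, and we do not claim a better bound for linear programming than these reformulations give.

We use the predictor-corrector pattern of [11], the Nesterov–Todd direction [16], and a wide neighborhood of the type introduced in [1] and extended to matrices in [8]. The Riemannian length of the feasible primal-dual path was computed in [17]. A Cauchy–Schwarz estimate for the length of primal paths, which is a continuous relative of the argument in [3], appears in [15]. Our lower bound uses a parametric linear program with exponentially many breakpoints, a phenomenon known from [12]. It counts linear segments in a neighborhood of the path, as is done in [2].

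**Contributions.** The parameter $\theta$ is defined in (2) below. The usual assumption on the start gives $\theta\le1$.

1. For any cone with a $\nu$-self-concordant barrier, the infeasible central path has length at most $\sqrt{\nu L(L+2\theta)}$. A scheme with one Newton matrix per iteration follows it in a proportional number of steps.
2. The standard infeasible predictor-corrector scheme needs $O(\sqrt{nL(L+\theta)})$ iterations. For $\theta\le1$, this improves $O(nL)$ to $O(\sqrt nL)$.
3. The classical long-step scheme, unchanged, needs $O(n(1+\theta)(1+L))$ iterations. For $\theta\le1$, this improves $O(n^2L)$ to $O(nL)$.
4. The bound of item 2 is also attained in a wide neighborhood.
5. Following the path by linear segments in a two-sided neighborhood can require $\Omega(\sqrt{n\theta L})$ segments. From a badly chosen start, both classical schemes can take exponentially many iterations.

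**Contents.** Section 2 contains the main lemma and the length estimate. Section 3 converts length into iterations and treats general cones. Sections 4 and 5 treat the predictor-corrector scheme and wide neighborhoods. Section 6 gives the lower bounds.

**Notation.** Let $\mathbb E$ be a Euclidean space. For pairs $z=(x,s)$ and $\hat z=(\hat x,\hat s)$ in $\mathbb E\times\mathbb E$, put
$$
Q(z)=\langle x,s\rangle,\qquad [z,\hat z]=\langle x,\hat s\rangle+\langle \hat x,s\rangle .
$$
Thus $Q(z+\hat z)=Q(z)+[z,\hat z]+Q(\hat z)$.

Let $K\subset\mathbb E$ be a closed convex pointed cone with nonempty interior, let $K^*$ be its dual, and put $\mathcal K=K\times K^*$. Let $F$ be a $\nu$-logarithmically homogeneous self-concordant barrier for $K$. The norm defined by $\nabla^2F(x)$ is $\|\cdot\|_x$, and its dual is $\|\cdot\|_x^*$. Throughout, $\varepsilon\in(0,1)$ and $L=\ln\frac1\varepsilon$.

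## 2 Infeasible central path: length estimate

Let $\mathcal M\subset\mathbb E\times\mathbb E$ be an affine subspace whose direction space $\mathcal L$ satisfies $\dim\mathcal L=\dim\mathbb E$ and $Q\ge0$ on $\mathcal L$. Following [7], we consider the problem
$$
\text{find } z^*\in\mathcal M\cap\mathcal K\ \text{ with }\ Q(z^*)=0. \tag{1}
$$
It includes monotone linear complementarity problems. It also includes the optimality conditions of
$$
\min\{\tfrac12\langle Cx,x\rangle+\langle c,x\rangle:\ Ax=b,\ x\in K\},\qquad C\succeq0,
$$
for which $\mathcal M=\{(x,s):Ax=b,\ s-Cx-c\in\operatorname{range}A^*\}$.

Choose $x_0\in\operatorname{int}K$ and $\mu_0>0$, and put
$$
s_0=-\mu_0\nabla F(x_0),\qquad g_0=Q(z_0)=\nu\mu_0 .
$$
Take any $d\in z_0-\mathcal M$ and define $\mathcal M_t=\mathcal M+td$. This is the set of points whose residuals are $t$ times those of $z_0$. We call $t$ the *level*. The *infeasible central path* is given by
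$$
z(t)\in\mathcal M_t,\qquad s(t)=-t\mu_0\nabla F(x(t)).
$$

Except in Remark 1, we assume that (1) has a solution $z^*$, and we put
$$
\theta=\frac{[z^*,z_0]}{g_0}. \tag{2}
$$
For the nonnegative orthant, the usual assumption is $x_0=s_0=\zeta e$ with $x^*,s^*\le\zeta e$. By complementarity, $x^*+s^*\le\zeta e$, so $\theta\le1$. The same holds for the semidefinite cone with $\zeta I$ in place of $\zeta e$.

### 2.1 Preliminaries on barriers and Newton systems

We use the following standard facts [14, 13]. First, $\nu\ge1$ and
$$
\langle\nabla F(x),x\rangle=-\nu,\qquad \|\nabla F(x)\|_x^*=\|x\|_x=\sqrt\nu .
$$
For $x,y\in\operatorname{int}K$ and $r=\|y-x\|_x$,
$$
\langle\nabla F(y)-\nabla F(x),y-x\rangle\ge\frac{r^2}{1+r}. \tag{3}
$$
Every $y$ with $r<1$ belongs to $\operatorname{int}K$ and satisfies
$$
(1-r)\|\cdot\|_x\le\|\cdot\|_y\le\frac{\|\cdot\|_x}{1-r},\qquad
\|\nabla F(y)-\nabla F(x)-\nabla^2F(x)(y-x)\|_x^*\le\frac{r^2}{1-r}. \tag{4}
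$$

The conjugate barrier $F_*$ for $K^*$ has the same properties. Let $\|\cdot\|_z$ be the local norm of $F(x)+F_*(s)$. When $s=-\mu\nabla F(x)$, it coincides with
$$
\|(u,v)\|_{x,\mu}=\big(\|u\|_x^2+(\|v\|_x^*/\mu)^2\big)^{1/2}.
$$
Centrality is measured by $\delta(z,\mu)=\|s/\mu+\nabla F(x)\|_x^*$. If $\delta=\delta(z,\mu)<1$, then $s\in\operatorname{int}K^*$ and $Q(z)\le(1+\delta)\nu\mu$.

By self-concordance, the logarithm of the local norm of a fixed vector changes at rate at most one along a unit-speed curve. Integrating the velocity, we see that a curve of length $\ell$ from $z$ to $\hat z$ satisfies
$$
\|\hat z-z\|_z\le e^\ell-1. \tag{5}
$$

For a self-adjoint operator $H\succ0$, put
$$
|h|_H^2=\langle H^{-1}h,h\rangle,\qquad \|(u,v)\|_H^2=\langle Hu,u\rangle+\langle H^{-1}v,v\rangle .
$$

**Lemma 1.** *For any $p\in\mathbb E\times\mathbb E$ and $h\in\mathbb E$, the system $\Delta=(u,v)\in p+\mathcal L$, $Hu+v=h$ has a unique solution. It satisfies*
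$$
\|\Delta\|_H^2=|h|_H^2-2Q(\Delta),\qquad \|\Delta\|_H\le|h|_H+(1+\sqrt2)\|p\|_H. \tag{6}
$$

*Proof.* The identity is the expansion of $|Hu+v|_H^2$. On $\mathcal L$ it gives $\|(u,v)\|_H\le|Hu+v|_H$. Hence the map $(u,v)\mapsto Hu+v$ from $\mathcal L$ to $\mathbb E$ is injective, and so bijective. Applying the same inequality to $\Delta-p\in\mathcal L$, we get $\|\Delta-p\|_H\le|h|_H+\sqrt2\|p\|_H$. ∎

**Lemma 2.** *The point $z(t)$ exists, is unique, and is continuously differentiable in $t$ on the interval $J=\{t>0:\mathcal M_t\cap\operatorname{int}\mathcal K\ne\emptyset\}$. If (1) is solvable, then $(0,1]\subset J$.*

*Proof.* Uniqueness follows from (3) and $Q\ge0$ on $\mathcal L$. By Lemma 1 and the implicit function theorem, the set of $t>0$ for which $z(t)$ exists is open, and $z(\cdot)$ is continuously differentiable on it. This set contains $1$. We show that it is closed in $J$.

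Let $t_j\to t\in J$, take $\hat z\in\mathcal M_t\cap\operatorname{int}\mathcal K$, and put $\hat z_j=\hat z+(t_j-t)d$. From $Q(z(t_j)-\hat z_j)\ge0$ we get
$$
[z(t_j),\hat z_j]\le t_jg_0+Q(\hat z_j).
$$
So the points $z(t_j)$ are bounded. Then the gradients $\nabla F(x(t_j))$ are bounded, and by convexity the values $F(x(t_j))$ are bounded above. Hence any limit point is interior and equals $z(t)$.

For the last claim, note that $tz_0+(1-t)z^*\in\mathcal M_t\cap\operatorname{int}\mathcal K$ for $t\in(0,1]$. ∎

### 2.2 Main lemma

Let $z\in\mathcal M_t$ with $t\in[0,1]$. Expanding $Q(z-tz_0-(1-t)z^*)\ge0$ gives the classical inequality [6, 10, 26]
$$
t[z,z_0]+(1-t)[z,z^*]\le Q(z)+t^2g_0+t(1-t)\theta g_0. \tag{7}
$$
For $z\in\mathcal K$, both terms on the left are nonnegative. The earlier analyses apply (7) at every iteration to bound the Newton direction. The next lemma needs it only at the last point.

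**Lemma 3.** *Let $1=t_0>t_1>\dots>t_N=t>0$ and $z_k\in\mathcal M_{t_k}$, and put $z=z_N$. Then*
$$
\sum_{k=0}^{N-1}\frac{Q(z_{k+1}-z_k)}{t_k-t_{k+1}}\ \ge\ \frac{Q(z_0-z)}{1-t}. \tag{8}
$$
*The same lower bound holds for $\int_t^1Q(y'(\tau))\,d\tau$, where $y(\tau)\in\mathcal M_\tau$ is any continuously differentiable curve with $y(t)=z$ and $y(1)=z_0$. Moreover, if $z\in\mathcal K$ and $Q(z)\le tg_0$, then*
$$
\frac{Q(z_0-z)}{1-t}\ge-\theta g_0. \tag{9}
$$

*Proof.* The quadratic form $Q$ is nonnegative on $\mathcal L$, so it is a convex function on $d+\mathcal L$. The vectors $(z_k-z_{k+1})/(t_k-t_{k+1})$ lie in $d+\mathcal L$. Their mean with weights $(t_k-t_{k+1})/(1-t)$ is $(z_0-z)/(1-t)$. Thus (8) is Jensen's inequality. The same argument applies to $y'(\tau)\in d+\mathcal L$.

For (9), inequality (7) gives $[z,z_0]\le Q(z)/t+tg_0+(1-t)\theta g_0$. Hence
$$
-Q(z_0-z)=[z,z_0]-g_0-Q(z)\le(1-t)\Big(\frac{Q(z)}t-g_0+\theta g_0\Big)\le(1-t)\theta g_0. \qquad∎
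$$

### 2.3 Length of the path

**Theorem 1.** *The infeasible central path satisfies*
$$
\int_\varepsilon^1\|z'(t)\|_{z(t)}\,dt\le\sqrt{\nu L(L+2\theta)}.
$$

*Proof.* Put $\mu=t\mu_0$. Differentiating $s=-\mu\nabla F(x)$ in $t$, we obtain
$$
\nabla^2F(x)\,tx'+ts'/\mu=-\nabla F(x).
$$
Taking the squared dual norm of both sides gives
$$
t^2\|z'\|_z^2+\frac{2t}{\mu_0}Q(z')=\nu .
$$
We divide by $t$, integrate, and use the Cauchy–Schwarz inequality and Lemma 3:
$$
\Big(\int_\varepsilon^1\|z'\|_z\,dt\Big)^2\le\int_\varepsilon^1\frac{dt}t\int_\varepsilon^1t\|z'\|_z^2\,dt
\le L\Big(\nu L-\frac{2Q(z_0-z(\varepsilon))}{\mu_0(1-\varepsilon)}\Big). \tag{10}
$$
Since $Q(z(\varepsilon))=\varepsilon g_0$, inequality (9) completes the proof. ∎

For a conic linear program with a feasible start, $Q(z')=0$ and the length is exactly $\sqrt\nu L$, as in [17]. Since $\sqrt{L(L+2\theta)}\le L+\theta$, infeasibility adds at most $\sqrt\nu\,\theta$, whatever the accuracy.

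## 3 Following the infeasible path: general cones

In this section we turn Theorem 1 into a criterion for iteration bounds, and apply it to a scheme that works for every cone. Define the local distance to the linear constraints by
$$
\rho(z,\mu)=\min\{\|p\|_{x,\mu}:\ z+p\in\mathcal M\}.
$$

**Theorem 2.** *Let $c\in(0,1]$, $t_0=1$, $t_{k+1}=(1-\alpha_k)t_k$ and $\mu_k=t_k\mu_0$. Suppose that $z_k\in\mathcal M_{t_k}$ and $\delta(z_k,\mu_k)\le\frac14$ for $k\le N$, and that*
$$
\alpha_k\ge\frac{c}{\sqrt\nu+\rho(z_k,\mu_k)},\qquad k<N.
$$
*If $t_N\ge\varepsilon$, then $N\le\frac4c\sqrt{\nu L(L+2\theta)}$.*

*Proof.* Put $r=\|x(t_k)-x_k\|_{x_k}$. Since $z_k-z(t_k)\in\mathcal L$, inequality (3) gives
$$
0\le Q(z_k-z(t_k))\le\mu_k\Big(\frac r4-\frac{r^2}{1+r}\Big).
$$
Hence $r\le\frac13$, and (4) yields $\|\cdot\|_{x_k,\mu_k}\le\frac32\|\cdot\|_{z(t_k)}$.

Let $\ell_k$ be the length of the path between the levels $t_{k+1}$ and $t_k$. The chord $z(t_{k+1})-z(t_k)$ belongs to $\alpha_k(\mathcal M-z_k)$. So (5) gives
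$$
\alpha_k\rho(z_k,\mu_k)\le\tfrac32(e^{\ell_k}-1).
$$
If $\ell_k\le1$, the right-hand side is at most $3\ell_k$, and therefore
$$
c\le\alpha_k\sqrt\nu+3\ell_k .
$$
If $\ell_k>1$, this inequality is trivial. We sum it over $k<N$, and use $\sum_k\alpha_k\le\ln\frac1{t_N}\le L$ and Theorem 1. ∎

Consider the following iteration. Given $z\in\mathcal M_t$, put $\mu=t\mu_0$ and $H=\mu\nabla^2F(x)$. Compute two directions from systems with the same matrix:
$$
\begin{aligned}
\Delta^c&\in\mathcal L, & Hu^c+v^c&=-s-\mu\nabla F(x),\\
\Delta^p&\in\mathcal M-z, & Hu^p+v^p&=\mu\nabla F(x).
\end{aligned}
$$
Then set
$$
\alpha=\frac1{10\max\{1,\|\Delta^p\|_{x,\mu}\}},\qquad z_+=z+\Delta^c+\alpha\Delta^p,\qquad t_+=(1-\alpha)t. \tag{11}
$$

**Theorem 3.** *The iterates of (11), started from $z_0$ and $t_0=1$, satisfy $z_k\in\mathcal M_{t_k}\cap\operatorname{int}\mathcal K$ and $Q(z_k)\le1.1\,t_kg_0$. If $t_N\ge\varepsilon$, then*
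$$
N\le100\sqrt{\nu L(L+2\theta)}.
$$

*Proof.* Clearly $z_+\in\mathcal M_{t_+}$. Assume that $\delta(z,\mu)\le0.1$. By (6), $\|\Delta^c\|_{x,\mu}\le0.1$. Hence $u=x_+-x$ has norm $r=\|u\|_x\le0.2$. With $\mu_+=(1-\alpha)\mu$, we have
$$
\frac{s_+}{\mu_+}+\nabla F(x_+)=\nabla F(x+u)-\nabla F(x)-\frac{\nabla^2F(x)u}{1-\alpha}.
$$
By (4) and $\alpha\le0.1$,
$$
\delta(z_+,\mu_+)\le\frac1{1-r}\Big(\frac{r^2}{1-r}+\frac{\alpha r}{1-\alpha}\Big)<0.1 .
$$
This proves the first claim by induction. Finally, (6) gives $\|\Delta^p\|_{x,\mu}\le\sqrt\nu+(1+\sqrt2)\rho(z,\mu)$, so Theorem 2 applies with $c=\frac1{25}$. ∎

**Remark 1.** Solvability need not be known in advance. Fix $\Theta\ge0$, and stop a method covered by Theorem 2 as soon as $[z_k,z_0]>(3+\Theta)g_0$. By (7), this certifies that no solution has $\theta\le\Theta$.

Suppose that the test has not fired at $z_N$, and that $t_N\ge\varepsilon$. By Lemma 2, the path exists on $[t_N,1]$. The bound $r\le\frac13$ and (4) give
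$$
\|s(t_N)-s_N\|_{x_N}^*\le\tfrac34\mu_N .
$$
Applying (4) to $F_*$, we see that $s(t_N)-s_N$ has local norm at most one at $s_N$. Hence $2z_N-z(t_N)\in\mathcal K$, and
$$
-Q(z_0-z(t_N))\le[z(t_N),z_0]\le2(3+\Theta)g_0 .
$$
Inequality (10) does not use solvability. Since $\frac{\ln(1/t)}{1-t}\le1+\ln\frac1t$, it bounds the squared length by $\nu L^2+4\nu(1+L)(3+\Theta)$. Thus within $O(\sqrt{\nu(1+L)(1+L+\Theta)})$ iterations, the method either reaches level $\varepsilon$ or produces the certificate.

## 4 Following the infeasible path: predictor-corrector scheme

In this section and the next, $\mathbb E$ is a space of real symmetric block-diagonal matrices of total order $n$, with the Frobenius norm $\|\cdot\|$. The cone $K=K^*$ consists of the positive semidefinite matrices, $F=-\ln\det$, and $\nu=n$. Diagonal matrices give the nonnegative orthant.

### 4.1 Preliminaries on Nesterov–Todd directions

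Given $x,s\succ0$, let $w\succ0$ satisfy $wsw=x$. Put
$$
V=w^{-1/2}xw^{-1/2}=w^{1/2}sw^{1/2},\qquad \bar u=w^{-1/2}uw^{-1/2},\qquad \bar v=w^{1/2}vw^{1/2}.
$$
The matrices $V^2$ and $xs$ are similar, so $\delta(z,\mu)=\|V^2/\mu-I\|$.

Let $T\in\mathbb E$ commute with $V$. The *direction in $p+\mathcal L$ with target $T$* is the solution $\Delta=(u,v)\in p+\mathcal L$ of
$$
\bar u+\bar v=V^{-1}T-V .
$$
For diagonal matrices, this is the usual equation $su+xv=T-xs$. Lemma 1 applies with $Hu=w^{-1}uw^{-1}$, and then
$$
\|\Delta\|_H^2=\|\bar u\|^2+\|\bar v\|^2,\qquad |h|_H=\|V^{-1}T-V\| .
$$
Writing $X\circ S=\frac12(XS+SX)$, we have
$$
M(a):=(V+a\bar u)\circ(V+a\bar v)=(1-a)V^2+aT+a^2\,\bar u\circ\bar v, \tag{12}
$$
$$
Q(z+a\Delta)=\operatorname{tr}M(a),\qquad \max\{\|\bar u\circ\bar v\|,\,|Q(\Delta)|\}\le\tfrac12\|\Delta\|_H^2. \tag{13}
$$

The following facts are standard.

**Lemma 4.** *If $M(a)\succ0$ for all $a\in[0,\alpha]$, then $z+\alpha\Delta\in\operatorname{int}\mathcal K$. If $z+a\Delta\in\operatorname{int}\mathcal K$ and $f$ is convex, then*
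$$
\sum_if\big(\lambda_i((x+au)(s+av))\big)\le\sum_if\big(\lambda_i(M(a))\big).
$$

*Proof.* Put $X=V+a\bar u$ and $S=V+a\bar v$. If $Xy=0$ or $Sy=0$, then $y^T(X\circ S)y=0$. So the first claim follows by continuity.

The matrix $XS$ is similar to $(x+au)(s+av)$ and has real eigenvalues. In an orthonormal basis that makes it triangular, these eigenvalues are the diagonal entries of $X\circ S$. The diagonal of a symmetric matrix is majorized by its spectrum, which gives the second claim. ∎

### 4.2 The scheme and its complexity

We consider the infeasible version of the scheme of [11], in the form used in [20], with the Nesterov–Todd direction. An iteration starts from $z\in\mathcal M_t$ with $\delta(z,\mu)\le\frac14$, where $\mu=t\mu_0$.

> **Predictor-corrector scheme**
>
> 1. Let $\Delta$ be the direction in $\mathcal M-z$ with target $0$. Take the largest $\alpha\le1$ such that, for all $a\in[0,\alpha)$, the point $z+a\Delta$ is interior and $\delta(z+a\Delta,(1-a)\mu)\le\frac12$.
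> 2. If $\alpha=1$, then $z+\Delta$ solves (1). Otherwise put $t_+=(1-\alpha)t$. From $z+\alpha\Delta$, take a full step along the direction in $\mathcal L$ with target $t_+\mu_0I$.

**Theorem 4.** *The iterates satisfy $z_k\in\mathcal M_{t_k}$, $\delta(z_k,t_k\mu_0)\le\frac14$ and $Q(z_k)\le\frac54t_kg_0$. If $t_N\ge\varepsilon$, then*
$$
N\le24\sqrt{nL(L+2\theta)}.
$$

*Proof.* Consider first the corrector, and put $\mu_+=t_+\mu_0$. At its starting point, $\|V^2-\mu_+I\|\le\mu_+/2$. So (6) gives
$$
\|\Delta\|_H^2\le\frac{(\mu_+/2)^2}{\mu_+/2}=\frac{\mu_+}2 .
$$
By (12) and (13),
$$
\|M(a)-\mu_+I\|\le\Big(\frac{1-a}2+\frac{a^2}4\Big)\mu_+,\qquad a\in[0,1].
$$
By Lemma 4, the whole step is interior and satisfies $\delta\le\frac12$, and its endpoint satisfies $\delta\le\frac14$.

For the predictor, put $\omega=\|\Delta\|_H/\sqrt\mu$. Then
$$
\Big\|\frac{M(a)}{(1-a)\mu}-I\Big\|\le\frac14+\frac{a^2\omega^2}{2(1-a)} .
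$$
Hence $\alpha\ge1/(2\max\{1,\omega\})$, again by Lemma 4.

The eigenvalues of $V^2$ lie in $[\frac34\mu,\frac54\mu]$. For any $u$ and $v$,
$$
\|u\|_x^2=\operatorname{tr}(V^{-1}\bar uV^{-1}\bar u),\qquad (\|v\|_x^*)^2=\operatorname{tr}(V\bar vV\bar v).
$$
Therefore $\|\cdot\|_H^2\le\frac43\mu\|\cdot\|_{x,\mu}^2$. By (6),
$$
\omega\le\sqrt{5n/4}+(1+\sqrt2)\sqrt{4/3}\,\rho(z,\mu)\le3\big(\sqrt n+\rho(z,\mu)\big).
$$
Thus Theorem 2 applies with $c=\frac16$. ∎

## 5 Following the infeasible path: wide neighborhoods

In a wide neighborhood, the iterates need not be close to the path in the local norm. We therefore sum directly over the iterations.

### 5.1 The classical long-step scheme

Fix $\gamma\in(0,1)$, $\eta\ge1$ and $\underline\sigma\in(0,\frac12]$. In this subsection, $\mu$ denotes the average gap $Q(z)/n$. The neighborhood is defined by
$$
z\in\mathcal M_t\cap\operatorname{int}\mathcal K,\qquad\lambda_{\min}(xs)\ge\gamma\mu,\qquad t\mu_0\le\eta\mu. \tag{14}
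$$

> **Long-step scheme**
>
> 1. Choose $\sigma_k\in[\underline\sigma,\frac12]$. Let $\Delta_k$ be the direction in $\mathcal M-z_k$ with target $\sigma_k\mu_kI$.
> 2. Take the largest $\alpha_k\le1$ for which $z_{k+1}=z_k+\alpha_k\Delta_k$ and $t_{k+1}=(1-\alpha_k)t_k$ satisfy (14) and $\mu_{k+1}\le(1-\alpha_k/100)\mu_k$.

If the supremum in step 2 is not attained, the limit point solves (1). For linear programs, this is Algorithm IPF of [23, Chapter 6], where the bound $O(n^2L)$ is proved.

**Theorem 5.** *If $\mu_N\ge\varepsilon\mu_0$, then*
$$
N\le\frac{\eta\,n\,(\theta+2/\gamma)\,(4+1000L)}{\underline\sigma(1-\gamma)}.
$$

*Proof.* Put
$$
c=\underline\sigma(1-\gamma),\qquad B=\eta n(\theta+2/\gamma),\qquad \omega_k^2=\|\Delta_k\|_H^2/\mu_k .
$$

We first bound a single step, omitting the index $k$. Let $0\le a\le1$ and $a\omega^2\le c$, and put $\mu(a)=Q(z+a\Delta)/n$. By (12) and (13),
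$$
\Big|\frac{\mu(a)}\mu-(1-a+a\sigma)\Big|\le\frac{a\sigma(1-\gamma)}2,\qquad
\frac{\lambda_{\min}(M(a))}\mu\ge\gamma(1-a+a\sigma)+\frac{a\sigma(1-\gamma)}2 .
$$
Hence $(1-a)\mu\le\mu(a)\le(1-a/4)\mu$ and $\lambda_{\min}(M(a))\ge\gamma\mu(a)>0$. By Lemma 4, the step $a$ is admissible. Thus
$$
\alpha_k\ge\min\{1,c/\omega_k^2\}. \tag{15}
$$
Also, (14) gives $\|\sigma\mu V^{-1}-V\|^2\le2n\mu/\gamma$. From (6) and $\langle\bar u,\bar v\rangle\le\frac14\|\bar u+\bar v\|^2$, we obtain
$$
\omega_k^2\le\frac{2n}\gamma-\frac{2Q(\Delta_k)}{\mu_k},\qquad Q(\Delta_k)\le\frac{g_0}{2\gamma}. \tag{16}
$$

Next we introduce a potential. Take $d=z_0-z^*$, so that $Q(d)=(1-\theta)g_0\le g_0$. Put
$$
\phi_k=[d,z_k],\qquad \Psi_k=t_k\phi_k/\mu_k .
$$
Since $\Delta_k+t_kd\in\mathcal L$, we have $Q(\Delta_k+t_kd)\ge0$. Therefore
$$
-\alpha_kQ(\Delta_k)\le t_k(\phi_{k+1}-\phi_k)+\alpha_kt_k^2g_0. \tag{17}
$$

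We claim that $|\Psi_k|\le B$. By (14), the right-hand side of (7) at $z_k$ is at most $B\mu_k$. This gives $\Psi_k\le B$ for all $k$, and $\Psi_k\ge-B$ when $t_k\le\frac12$. Suppose that $t_k>\frac12$. For $i<k$, inequalities (16) and (17) give
$$
\phi_{i+1}-\phi_i\ge-2\alpha_ig_0/\gamma .
$$
Since $\sum_{i<k}\alpha_i\le\ln2$ and $\phi_0=(2-\theta)g_0$, we get $\phi_k\ge-(\theta+2/\gamma)g_0$. Hence $\Psi_k\ge-B$ in this case too.

Put $\xi_k=\ln(\mu_k/\mu_{k+1})$, so that $\alpha_k\le100\xi_k$. We show that
$$
c\le2(\Psi_{k+1}-\Psi_k)+1000B\xi_k. \tag{18}
$$
If $\alpha_k\ge\frac12$, the right-hand side is at least $-4B+5B\ge c$.

If $\alpha_k<\frac12$, put $q_k=\frac{\mu_{k+1}}{(1-\alpha_k)\mu_k}$. Then $-\xi_k\le q_k-1\le2\alpha_k$, so $|q_k-1|\le200\xi_k$. By (15)–(17),
$$
c\le\alpha_k\omega_k^2\le\Big(\frac{2n}\gamma+2\eta n\Big)\alpha_k+2(q_k\Psi_{k+1}-\Psi_k)
\le2(\Psi_{k+1}-\Psi_k)+600B\xi_k .
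$$
This proves (18). Summing it over $k<N$ gives $cN\le4B+1000BL$. ∎

### 5.2 A scheme with the square-root bound

Put $\mu=t\mu_0$ again. Fix $\gamma\in(0,\frac12]$, and let $\beta=\frac1{64}$ and $\kappa=4\beta\gamma/\sqrt n$. Writing $(\cdot)^+$ for the positive part of a matrix, define
$$
P=(\gamma\mu I-V^2)^+,\qquad R=(V^2-\gamma\mu I)^+ .
$$
In the manner of [1, 8], we use the neighborhood
$$
z\in\mathcal M_t\cap\operatorname{int}\mathcal K,\qquad Q(z)\le n\mu,\qquad\|P\|\le\beta\gamma\mu. \tag{19}
$$
The last condition holds whenever $\lambda_{\min}(xs)\ge\gamma\mu$.

> **Wide-neighborhood scheme**
>
> 1. Let $\Delta(\alpha)$ be the direction in $-\alpha td+\mathcal L$ with target $T(\alpha)=(1-\alpha)\big(\gamma\mu I+(1-\kappa)R\big)$.
> 2. Take the largest $\alpha\in[0,\frac12]$ for which $z_+=z+\Delta(\alpha)$ and $t_+=(1-\alpha)t$ satisfy (19).

The direction is affine in $\alpha$, so one factorization per iteration suffices.

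**Theorem 6.** *The scheme is well defined. If $t_N\ge\varepsilon$, then*
$$
N^2\le\frac{128}\gamma\,nL(3L+2\theta).
$$

*Proof.* We have $V^{-1}T-V=-\alpha V+(1-\alpha)V^{-1}(P-\kappa R)$. By (19),
$$
V^2\succeq(1-\beta)\gamma\mu I,\qquad \|V^{-1}R\|\le\|V\|\le\sqrt{n\mu}.
$$
Hence $\|V^{-1}T-V\|\le\sqrt\mu\,(\alpha\sqrt n+4\beta\sqrt\gamma)$. Since $32\beta=\frac12$, identity (6) gives
$$
\|\Delta(\alpha)\|_H^2\le\mu\Big(2\alpha^2n+\frac{\beta\gamma}2\Big)-2Q(\Delta(\alpha)). \tag{20}
$$

Let us check that every $\alpha\le\frac12$ with $\|\Delta(\alpha)\|_H^2\le\beta\gamma\mu$ is admissible. The new point is interior, because $\|\bar u\|,\|\bar v\|<\lambda_{\min}(V)$. Put $\mu_+=(1-\alpha)\mu$. By (13), both $\|\bar u\circ\bar v\|$ and $|Q(\Delta)|$ are at most $\beta\gamma\mu_+$. Since $T\succeq\gamma\mu_+I$,
$$
\|(\gamma\mu_+I-M(1))^+\|\le\|\bar u\circ\bar v\|\le\beta\gamma\mu_+ .
$$
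Lemma 4 transfers this bound to the new point. Further, $\operatorname{tr}R\le(1-\gamma)n\mu+\beta\gamma\sqrt n\,\mu$, and so
$$
Q(z_+)=\operatorname{tr}T+Q(\Delta)\le\mu_+\big(n-\kappa(1-\gamma)n+\beta\gamma(\sqrt n+1)\big)\le n\mu_+ .
$$

Since $Q(\Delta(0))\ge0$, inequality (20) now shows that all small $\alpha$ are admissible. The admissible set is closed. So the chosen step exists and is positive. By continuity, it satisfies either $\alpha=\frac12$ or $\|\Delta(\alpha)\|_H^2\ge\beta\gamma\mu$. In both cases,
$$
\beta\gamma\le\|\Delta(\alpha)\|_H^2/\mu+\alpha^2n .
$$
We combine this with (20) and divide by $\alpha_k$:
$$
\frac{\gamma}{128\,\alpha_k}\le3n\alpha_k-\frac2{\mu_0}\cdot\frac{Q(z_{k+1}-z_k)}{t_k-t_{k+1}} .
$$
By Lemma 3 and $\sum_k\alpha_k\le L$, it follows that $\sum_k1/\alpha_k\le\frac{128}\gamma n(3L+2\theta)$. It remains to use $N^2\le\sum_k\alpha_k\cdot\sum_k1/\alpha_k$. ∎

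## 6 Following the infeasible path: lower bounds

In this section we show that the dependence on $n$ and $\theta$ in Theorem 4 cannot be improved.

**Theorem 7.** *Let $k\ge4$, $m\ge1$ and $n\ge2km$ be integers, and let $G\ge1$. There is a linear program with $n$ nonnegative variables, and a centered start with $\mu_0=1$ and*
$$
n\theta\le n+64\,G\,m\,4^k,
$$
*that have the following property. Consider a polygonal line from $z_0$ to level $2^{-m}$ whose points $z\in\mathcal M_t$ satisfy $z\ge0$ and $x_is_i\le Gt$ for all $i$. Then this line has at least $m2^{k-4}$ segments.*

*Proof.* Put $D=8G$, and define
$$
Y_j=4^{k-j+1}-3^{k-j+1},\qquad c_j=3^{k-j}+2Y_{j+1}.
$$
Then $Y_{k+1}=0$ and $Y_j=c_j+2Y_{j+1}$. For $\tau\in(0,\frac12]$, consider the block
$$
\min_{p,q\ge0}\ \sum_{j=1}^kc_j(p_j+q_j)\quad\text{s.t.}\quad p_1-q_1=D(t-\tau),\quad p_{j+1}-q_{j+1}=2(p_j+q_j)-Dt\ \ (j<k).
$$
The problem to be solved is the one with $t=0$. For $t=1$, the block is strictly primal and dual feasible, and we start from its central point with $\mu_0=1$. Then $\mathcal M_t$ is given by the displayed equations and the unperturbed dual equations.

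The full program consists of the blocks with $\tau=2^{-1},\dots,2^{-m}$, together with $n-2km$ further variables. Each further variable has cost $1$, occurs in no equation, and starts at $x_i=s_i=1$.

The dual slacks of $p_j$ and $q_j$ are $c_j+2y_{j+1}\mp y_j$, where $y_{k+1}=0$. If all slacks are nonnegative, backward induction gives $|y_j|\le Y_j$. So the sum of these two slacks lies in $[2\cdot3^{k-j},2Y_j]$. At every point allowed in the theorem, it follows that
$$
\min\{p_j,q_j\}\le Gt\,3^{j-k}.
$$
Put $a_j=(p_j-q_j)/(Dt)$ and $\chi(a)=2|a|-1$. Then $a_1=1-\tau/t$, and
$$
|a_{j+1}-\chi(a_j)|=\frac{4\min\{p_j,q_j\}}{Dt}\le\frac{3^{j-k}}2 .
$$
The map $\chi$ is 2-Lipschitz. Writing $\chi^j$ for its $j$th iterate, we obtain
$$
|a_j-\chi^{j-1}(1-\tau/t)|\le\frac14\sum_{l\ge1}\Big(\frac23\Big)^l=\frac12,\qquad j\le k. \tag{21}
$$

Let us bound $\theta$. The map $\chi$ preserves $[-1,1]$. So at the start, (21) gives $p_j+q_j\le\frac32D+2G\le2D$. At a solution, complementarity gives $\min\{p_j,q_j\}=0$, and hence $p_j+q_j=2^{j-1}D\tau$. Thus one block contributes to $[z^*,z_0]=n\theta$ at most
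$$
\sum_{j=1}^k2Y_j\big(2D+2^{j-2}D\big)\le8D\,4^k=64G\,4^k .
$$
Each further variable contributes $1$.

It remains to count segments. By induction, $\chi^j$ takes the values $1$ and $-1$ alternately on the multiples of $2^{1-j}$ in $[-1,1]$. In the block with parameter $\tau$, consider the $2^{k-3}+1$ levels $t\in[\tau,2\tau]$ at which $1-\tau/t$ is a multiple of $2^{2-k}$. Mark the first point of the line at each of these levels.

By (21), the linear function $p_k-q_k$ alternates in sign at the marked points. Hence, for any three consecutive marks, the line has a vertex strictly between the first and the third. This gives $2^{k-4}$ vertices for each block. Different blocks use nonoverlapping parts of the line. ∎

**Corollary 1.** *Let $\Theta\ge2$ and $\varepsilon=2^{-m}$. Suppose that $m\log_2(n\Theta)\le n$ and $2^{16}m\le n\Theta$. Then, on some linear program with $n$ variables and $\theta\le\Theta$, the predictor-corrector scheme needs at least $\sqrt{n\Theta m}/900$ iterations to reach level $\varepsilon$.*

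*Proof.* Each iteration consists of two segments on which $\delta\le\frac12$, so we may take $G=\frac32$. Let $k$ be the largest integer with $192\,m\,4^k\le n\Theta$. The assumptions give $k\ge4$ and $2km\le n$. Theorem 7 then gives $\theta\le\Theta$ and at least $m2^{k-5}\ge\sqrt{n\Theta m}/900$ iterations. ∎

In this range of parameters, Theorem 4 is therefore sharp up to a constant factor whenever $L=O(\Theta)$. In particular, with $\theta\le2$, merely halving the residuals can take $\Omega(\sqrt n)$ iterations. For $L\gg\Theta$, we do not claim a matching lower bound on the number of iterations.

**Remark 2.** Theorem 7 also applies to the long-step scheme. Along each of its steps, the gap is a quadratic function that initially decreases and ends below its initial value. Hence it never exceeds $g_0=n$, and $x_is_i\le2nt$ while $t\ge\frac12$. Taking $m=1$, $n=2k$ and $G=2n$, we find that $2^{n/2-4}$ iterations are needed to halve the residuals, although $\ln\theta=O(n)$. So in neither Theorem 4 nor Theorem 5 can the dependence on $\theta$ be replaced by a polynomial in $n$ and $\ln\theta$.
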